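\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[teo]{Remark}
\newcommand{\der}{\mathrm{d}}
\newcommand{\Kf}{K_{\mathrm{fm}}}
\newcommand{\kf}{k_{\mathrm{fm}}}
\allowdisplaybreaks

\title{The scaling hypothesis for free-molecular coagulation and the long-time limit of a two-dimensional model with fusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the scaling hypothesis for Smoluchowski's coagulation equation with the free-molecular kernel $(v^{1/3}+v'^{1/3})^{2}(1/v+1/v')^{1/2}$: after rescaling, all solutions of finite mass converge to the same self-similar profile. The rate is algebraic when the second moment is finite. We then consider particles described by volume and surface area which fuse at a finite rate of order $a^{\mu}v^{\sigma}$, $\mu>0$. We prove that they approach the same profile, carried by spheres, if and only if $\frac23\mu+\sigma>-\frac56$.
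\end{abstract}

\tableofcontents

\section{Introduction}

Aerosol particles grow by collisions, and between collisions they relax towards a spherical shape. The model of Koch and Friedlander \cite{KF} follows both effects through the density $f$ of particles with surface area $a$ and volume $v$:
\begin{equation}\label{2d}
\partial_tf+\frac1\Lambda\partial_a\big[r(a,v)(c_0v^{2/3}-a)f\big]=\mathbb K[f],\qquad c_0=(36\pi)^{1/3}.
\end{equation}
Here $r/\Lambda$ is the fusion rate, and $\mathbb K$ is the coagulation operator with kernel $K(a,v,a',v')$, under which areas and volumes add. Cristian and Vel\'azquez \cite{CV} proved that, on bounded time intervals and as $\Lambda\to0$, equation \eqref{2d} reduces to Smoluchowski's equation for spheres. This leaves open what happens for large times, both in the reduced equation and in \eqref{2d} with $\Lambda$ fixed.

We address these questions for particles that are small compared with the mean free path of the gas, as in the flame reactors that motivate the model. For such spheres the collision rate is the \emph{free-molecular kernel}
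\begin{equation}\label{kernel}
\Kf(v,v')=\big(v^{1/3}+v'^{1/3}\big)^2\Big(\frac1v+\frac1{v'}\Big)^{1/2},
\end{equation}
and the reduced equation is
\begin{equation}\label{1d}
\partial_tF(v)=\frac12\int_0^v\Kf(v-v',v')F(v-v')F(v')\der v'-F(v)\int_0^\infty\Kf(v,v')F(v')\der v'.
\end{equation}
In 1972, Lai, Friedlander, Pich and Hidy \cite{Lai} computed a self-similar solution of \eqref{1d} numerically, with typical volume of order $t^{6/5}$. Its profile is called the self-preserving size distribution. The claim that it describes every solution for large times is the \emph{scaling hypothesis}. It is supported by simulations and widely used in aerosol science, see \cite{Fr,LZ}.

Our main result is a proof of this claim. We then deduce that the same distribution attracts the solutions of \eqref{2d}, for every $\Lambda>0$, exactly when large, nearly spherical particles fuse faster than they collide. The kernel in \eqref{2d} may depend on the area.

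The proof rests on an energy estimate. Given two solutions with equal mass, we measure the Laplace transform of the difference of their mass distributions in $H^1(0,\infty)$. The function $\Kf(\cdot,1)$ is a positive combination of a constant, of the functions $1/(v+\theta)$ with $\theta<1$, and of the functions $v/(v+\theta)$ with $\theta>1$. For each of these, the derivative of the energy is an explicit combination of weighted $L^2$ norms. The constant part dissipates. Together with the rescaling, this outweighs the growth caused by the other two parts as soon as two moments obey explicit bounds, and we prove that these bounds hold in the long run.

The scaling hypothesis is known for the solvable kernels $2$, $v+v'$ and $vv'$, see Menon and Pego \cite{MP}. The closest earlier result for non-solvable kernels is due to Ca\~nizo and Throm \cite{CT}, who treat $2+\varepsilon W$ with $W$ bounded and homogeneous of degree zero and $\varepsilon$ small. For the diagonal kernel, convergence can fail \cite{LNV}. Self-similar profiles have been constructed for large classes of kernels \cite{EMR,FL}, and they are known to be unique near the constant kernel \cite{NTV,Th} and for $(vv')^{-\alpha}$ \cite{La}, but these stationary results do not give convergence. The kernel \eqref{kernel} has homogeneity $\frac16$, is unbounded at both ends and contains no small parameter. For \eqref{2d}, self-similar solutions were constructed in \cite{CV0} when fusion and coagulation scale in the same way. We know of no earlier result on convergence to a profile for that model.

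Several ideas below come from earlier work. The transform $\int(1-e^{-qv})F(\der v)$ is the main tool of \cite{MP}. Contraction in norms built on it was proved for the solvable kernels in \cite{CLT}, and quadratic functionals were used for the constant kernel in \cite{LM,CMM}. In \cite{NTV}, a non-constant kernel is made to act on Laplace transforms by continuing it analytically to the negative axis. The non-explicit moment estimates in Proposition \ref{rough} are of the type found in \cite{EM,FL}.

\subsection{Notations and plan of the paper}

We write $\mathscr M_+$ for non-negative Radon measures, with the topology given by compactly supported continuous test functions. We also use the following conventions.
\begin{itemize}
\item $\eta=(a,v)$, $\langle F,\varphi\rangle=\int\varphi\,\der F$ and $M_p=M_p(F)=\langle F,v^p\rangle$.
\item $\chi_\varphi(v,v')=\varphi(v+v')-\varphi(v)-\varphi(v')$, and likewise for functions of $\eta$.
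\item $x\lesssim y$ means $x\le Cy$ for a constant $C$ whose value plays no role. All decimal constants come from elementary expressions or from values of Euler's Beta function $\mathrm B$.
\item For $\lambda>0$, the mass-preserving dilation $\mathcal S_\lambda$ is given by
\[
\langle\mathcal S_\lambda F,\varphi\rangle=\lambda\langle F,\varphi(v/\lambda)\rangle,\qquad
\langle\mathcal S_\lambda f,\varphi\rangle=\lambda\langle f,\varphi(a/\lambda^{2/3},v/\lambda)\rangle .
\]
\item $s(t)=(25t/9)^{6/5}$, so that $\dot s=\frac{10}3s^{1/6}$. We put $\tilde F(t)=\mathcal S_{s(t)}F(t)$ and $\tilde f(t)=\mathcal S_{s(t)}f(t)$.
\end{itemize}

The results are stated in the next subsection. Section \ref{sec:contr} contains the energy estimate. In Section \ref{sec:1d} we bound the moments and prove convergence for \eqref{1d}. Section \ref{sec:2d} treats \eqref{2d}.

\subsection{Setting and main results}

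\subsection*{The case of spherical particles}

We have
\begin{equation}\label{Kbounds}
v^{2/3}v'^{-1/2}\le \Kf(v,v')\le4\sqrt2\,v^{2/3}v'^{-1/2}\qquad\text{for }v'\le v.
\end{equation}
Hence $\Kf|\chi_\varphi|\lesssim v^{2/3}v'^{1/2}$ for $v'\le v$ if $\varphi$ is Lipschitz with $\varphi(0)=0$. This explains the moment of order $\frac12$ in the next definition.

\begin{defi}\label{def1}
Let $I$ be an interval. We call $F\in C(I;\mathscr M_+(\mathbb R_{>0}))$ a solution of \eqref{1d} on $I$ if $M_{1/2}+M_1$ is locally bounded on $I$ and, for $\varphi\in C^1_c(\mathbb R_{>0})$ and $t_1,t_2\in I$,
\begin{equation}\label{weak}
\langle F(t_2),\varphi\rangle-\langle F(t_1),\varphi\rangle=\frac12\int_{t_1}^{t_2}\iint\Kf\,\chi_\varphi\,F(t,\der v)F(t,\der v')\,\der t .
\end{equation}
\end{defi}

Solutions exist. For instance, the discrete equation with a kernel bounded by $C(i+j)$ has a global mass-conserving solution for every initial datum of finite mass \cite{BC}, and $\Kf$ obeys this bound on the positive integers. By multiplying $F$ by a constant and changing the unit of time, we can always assume that $M_1=1$.

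For measures with $M_1=1$ and $M_0+M_2<\infty$ we define
\begin{equation}\label{dist}
d(F_1,F_2)^2=\int_0^\infty\big(m'(q)^2+1.44\,m(q)^2\big)\der q,\qquad m(q)=\langle F_1-F_2,ve^{-qv}\rangle .
\end{equation}
This is a distance, and $d(F_1,F_2)\lesssim\langle F_1+F_2,v^{1/2}+v^{3/2}\rangle$.

\begin{teo}\label{main}
There is $G\in\mathscr M_+(\mathbb R_{>0})$ with $M_1(G)=1$, $M_0(G)\le1.25$ and $M_2(G)\le2.41$ such that $F_G(t):=\mathcal S_{1/s(t)}G$ solves \eqref{1d} on $(0,\infty)$ and the following holds. If $F$ is any solution of \eqref{1d} on $[0,\infty)$ with $M_1(F(0))=1$, then
\begin{equation}\label{conv}
\lim_{t\to\infty}\langle\tilde F(t),\varphi\rangle=\langle G,\varphi\rangle
\end{equation}
for every continuous $\varphi$ with $|\varphi|\lesssim1+v$. If in addition $M_2(F(0))<\infty$, then
\begin{equation}\label{rate}
d(\tilde F(t),G)=O(t^{-1/300})\qquad\text{as }t\to\infty .
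\end{equation}
\end{teo}

\begin{rmk}
For densities, \eqref{conv} reads $s(t)^2F(t,s(t)v)\rightharpoonup G(v)$. The choice $\varphi=1$ shows that the number of particles behaves like $ct^{-6/5}$, with the same constant $c$ for all data of unit mass. We have not tried to optimize the exponent in \eqref{rate}.
\end{rmk}

\subsection*{The case of a finite fusion rate}

Let $K$ be continuous, symmetric in $\eta,\eta'$, and bounded above and below by positive multiples of $\Kf(v,v')$. These are the bounds of \cite{CV} with $\alpha=\frac12$ and $\beta=\frac23$. We assume that $K$ is homogeneous and that spheres collide at the free-molecular rate:
\begin{equation}\label{Khyp}
\begin{aligned}
K(\lambda^{2/3}a,\lambda v,\lambda^{2/3}a',\lambda v')&=\lambda^{1/6}K(a,v,a',v'),\\
K(c_0v^{2/3},v,c_0v'^{2/3},v')&=\Kf(v,v').
\end{aligned}
\end{equation}
The fusion rate is continuous and satisfies, with $R_0,R_1,\mu>0$ and $\sigma\in\mathbb R$,
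\begin{equation}\label{rhyp}
R_0a^\mu v^\sigma\le r(a,v)\le R_1a^\mu v^\sigma .
\end{equation}

\begin{defi}\label{def2}
We call $f\in C([0,\infty);\mathscr M_+(\mathbb R^2_{>0}))$ a solution of \eqref{2d} if each $f(t)$ is supported in $\{a\ge c_0v^{2/3}\}$, the function $\langle f(t),v^{-1/2}+v+a^{\mu+1}v^\sigma\rangle$ is locally bounded, and
\begin{equation}\label{weak2}
\frac{\der}{\der t}\langle f,\varphi\rangle=\frac12\iint K\chi_\varphi\,f(\der\eta)f(\der\eta')-\frac1\Lambda\big\langle f,r\,(a-c_0v^{2/3})\,\partial_a\varphi\big\rangle
\end{equation}
holds in time-integrated form for all $\varphi\in C^1(\mathbb R^2_{>0})$ with $\varphi$ and $\partial_a\varphi$ bounded.
\end{defi}

Such solutions are constructed in \cite[Theorem 1.4 and Proposition 2.9]{CV}, for example for $r=a^\mu v^\sigma$ and compactly supported data. We do not use that construction.

\begin{teo}\label{main2}
Let $K$ and $r$ be as above, let $\Lambda>0$, and let $f$ be a solution of \eqref{2d} with $\langle f(0),v\rangle=1$. Let $G$ be as in Theorem \ref{main}. Then
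\begin{equation}\label{conv2}
\lim_{t\to\infty}\langle\tilde f(t),\varphi\rangle=\int\varphi(c_0v^{2/3},v)\,G(\der v)
\end{equation}
holds for all continuous $\varphi$ with $|\varphi|\lesssim1+v$ if and only if $\frac23\mu+\sigma>-\frac56$.
\end{teo}

\begin{rmk}
The borderline case $\frac23\mu+\sigma=-\frac56$ is the one studied in \cite{CV0}. We do not identify the limit at or below this threshold.
\end{rmk}

\section{A contraction estimate for the free-molecular kernel}\label{sec:contr}

\subsection{Reduction to collisions with particles of one size}

The goal of this section is the following estimate.

\begin{prop}[Contraction]\label{contraction}
Let $t_0>0$ and let $F_1,F_2$ be solutions of \eqref{1d} on $[t_0,\infty)$ such that
\begin{equation}\label{good}
M_1(\tilde F_i(t))=1,\qquad M_0(\tilde F_i(t))\le1.25,\qquad M_2(\tilde F_i(t))\le2.41
\end{equation}
for $t\ge t_0$. Then $d(\tilde F_1(t),\tilde F_2(t))\le(t_0/t)^{1/300}\,d(\tilde F_1(t_0),\tilde F_2(t_0))$ for $t\ge t_0$.
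\end{prop}

Throughout the section, $g$ is a signed measure on $\mathbb R_{>0}$ with $\langle|g|,1+v^2\rangle<\infty$ and $\langle g,v\rangle=0$. We put
\[
w(q)=\langle g,1-e^{-qv}\rangle,\qquad m=w',\qquad n=-m',\qquad X=\int_0^\infty n^2\der q,\qquad Y=\int_0^\infty m^2\der q .
\]
Then $w(0)=0$ and $m\in H^1_0(0,\infty)$. Let $\kf(v)=\Kf(v,1)$. For a function $0\le k\lesssim\kf$ and $L>0$ we define
\begin{gather*}
u(q)=\langle g,(1-e^{-qv})k(v)\rangle,\qquad V=(1-e^{-q})u,\\
E_0[k]=-\int_0^\infty w'V'\der q,\qquad E_1[k]=-\int_0^\infty w''V''\der q,\qquad Q_L[k]=E_1[k]+L^2E_0[k].
\end{gather*}
Thus $E_0$ and $E_1$ are the rates of change of $Y/2$ and $X/2$ caused by collisions with particles of volume one.

These quantities are finite. Indeed, for $\Phi_v(q)=ve^{-qv}$ scaling gives $\|\Phi_v\|_{H^1}+v\|\partial_v\Phi_v\|_{H^1}\lesssim v^{1/2}+v^{3/2}$, so by \eqref{Kbounds}
\begin{equation}\label{bochner}
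\Kf(v,v')\,\|\Phi_{v+v'}-\Phi_v-\Phi_{v'}\|_{H^1}\lesssim v^{2/3}+v^{5/3}\qquad\text{for }v'\le v,
\end{equation}
and $V'=-\langle g,k(v)(\Phi_{v+1}-\Phi_v-\Phi_1)\rangle$. The same bound justifies Fubini's theorem when $\kf$ is written as an integral of non-negative functions.

\begin{prop}\label{form}
For every $L>0$ we have $Q_L[\kf]\le A(L)X-B(L)L^2Y$, where for $L\le1$
\[
A(L)=0.81+0.294\big(\tfrac54+\tfrac34L^2\big)L^{-3/2},\qquad B(L)=4+0.38\min\big\{1,\tfrac1{4L^2}\big\},
\]
and for $L>1$
\[
A(L)=0.377+\frac{0.518}L+0.4331L^{1/6},\qquad B(L)=0.058+\frac{6.375}L-\frac{2.35}{L^2}-0.4331L^{1/6}.
\]
\end{prop}

\begin{lem}\label{parabolas}
For every $y>0$,
\[
y^{1/6}A(1.2/y)\le0.71+0.55y+0.09y^2,\qquad y^{1/6}B(1.2/y)\ge\Pi(y):=-0.48+4y-0.715y^2 .
\]
\end{lem}

\begin{proof}[Proof of Proposition \ref{contraction}]
Take $g=F_1(t)-F_2(t)$ and $h=\frac12(F_1(t)+F_2(t))$. By the remark after \eqref{Kbounds} and a cut-off, \eqref{weak} holds for Lipschitz $\varphi$ with $\varphi(0)=0$. Testing with $ve^{-qv}$ gives
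\[
\partial_tm(q)=-\int\partial_q\Big[(1-e^{-qv'})\big\langle g,(1-e^{-qv})\Kf(v,v')\big\rangle\Big]h(\der v').
\]
By \eqref{bochner}, $m$ is locally Lipschitz in time with values in $H^1$.

Let $\ell=1.2\,s(t)$ and $\mathcal E=X+\ell^2Y$, so that $d(\tilde F_1,\tilde F_2)^2=\mathcal E/s$. Fix $v'$ and let $\hat g$ be the image of $g$ under $v\mapsto v/v'$. Then $X(g)=v'^3X(\hat g)$ and $Y(g)=v'Y(\hat g)$. By homogeneity, the contribution of $v'$ to $\frac12(\dot X+\ell^2\dot Y)$ is $v'^{1/6}v'^3Q_{\ell/v'}[\kf]$, evaluated at $\hat g$. With $\tilde h=\mathcal S_sh$, Proposition \ref{form} therefore yields
\[
\frac{s^{5/6}}2\dot{\mathcal E}\le X\int y^{1/6}A(1.2/y)\,\tilde h(\der y)+\ell^2Y\Big(\frac{10}3-\int y^{1/6}B(1.2/y)\,\tilde h(\der y)\Big).
\]
By Lemma \ref{parabolas} and \eqref{good}, the first integral is at most $1.6544$ and the second is at least $1.6768$. So the coefficients of $X$ and of $\ell^2Y$ are both below $\frac53-\frac1{100}$. Hence $\dot{\mathcal E}\le0.994\,(\dot s/s)\,\mathcal E$, that is, $t^{0.0072}\mathcal E/s$ is non-increasing.
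\end{proof}

\begin{proof}[Proof of Lemma \ref{parabolas}]
\textbf{Step 1. The bound for $A$.} For $y<1.2$, the left side is at most $0.4465+0.377y^{1/6}+0.432y^{7/6}$. It suffices to insert $y^{1/6}\le0.68+0.47y$ and $y^{7/6}\le\frac56y+\frac16y^2$.

For $y\ge1.2$, it is at most $0.81y^{1/6}+0.242y^{-1/3}+0.28y^{5/3}$. We use $y^{5/3}\le\frac2{3c}y^2+\frac{c^2}3y$. On $[1.2,3.3]$ we take $c=1.2$ and $y^{1/6}\le\frac56+\frac y6$, and obtain the bound $0.903+0.27y+0.156y^2$. Its difference with the right side is convex and is negative at both endpoints. On $[3.3,\infty)$ we take $c=2.1$. It remains to see that $0.81y^{1/6}+0.242y^{-1/3}\le0.71+0.138y$. This holds at $y=3.3$, and the left side has derivative less than $0.135$.

\textbf{Step 2. The bound for $B$.} For $y<1.2$, it is enough to show that
\[
y^{1/6}\big(0.058+y(5.3-1.64y)\big)+0.03\ge y(4-0.715y).
\]
On $[0.4,1.2]$, concavity gives $y^{1/6}\ge0.77+0.21y$, and $(0.77+0.21y)(5.3-1.64y)\ge4-0.715y$. On $(0,0.4]$ we have $5.3-1.64y\ge1.25(4-0.715y)$. With $z=y^{1/6}$, the claim then follows from $4z^6(1-1.25z)\le0.088z\le0.058z+0.03$.

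On $[1.2,2.4]$ we have $y^{1/6}\ge0.904+0.105y\ge1.03$. Thus $y^{1/6}B-\Pi\ge0.7829y^2-3.58y+4.096$, which has negative discriminant.

For $y\ge2.4$ the left side is $4.38y^{1/6}$. Its values at $2.4$, $2.5$, $2.6$ exceed $5.06$, $5.1$, $5.13$ respectively. These numbers bound $\Pi$ on $[2.4,2.5]$, $[2.5,2.6]$ and $[2.6,\infty)$.
\end{proof}

\subsection{Decomposition of the kernel}

We define
\begin{align*}
\rho_-(\theta)&=\frac1\pi\Big(\frac{1-\theta}\theta\Big)^{1/2}\Big(1+\theta^{1/3}-\frac12\theta^{2/3}\Big),&k_-(v)&=\int_0^1\frac{\rho_-(\theta)}{v+\theta}\der\theta,\\
\rho_+(\theta)&=\frac{\sqrt3}{2\pi}\Big(1-\frac1\theta\Big)^{1/2}\big(\theta^{-1/3}+2\theta^{-2/3}\big),&k_+(v)&=\int_1^\infty\frac{v\,\rho_+(\theta)}{v+\theta}\der\theta .
\end{align*}

\begin{lem}\label{decomp}
We have $\kf=\kappa+k_-+k_+$ with a constant $\kappa>4$. Moreover,
\begin{equation}\label{rhominus}
\int_0^1\rho_-\der\theta\le0.7,\qquad\rho_-(\theta)\le\frac{1.3}{\pi\sqrt\theta},\qquad\int_0^1\frac{\theta\rho_-(\theta)}{\theta^2+1/4}\der\theta\ge0.38 .
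\end{equation}
\end{lem}

\begin{proof}
The function $\kf(v)=(1+v^{1/3})^2\sqrt{1+v}/\sqrt v$ is analytic in $\mathbb C\setminus(-\infty,0]$. Its imaginary part at $-\theta+i0$ is $-\pi\rho_-(\theta)$ for $\theta<1$ and $\pi\theta\rho_+(\theta)$ for $\theta>1$. Let $\rho_0=\frac{\sqrt3}{2\pi}(\theta^{-1/3}+2\theta^{-2/3})$, so that $v^{2/3}+2v^{1/3}=\int_0^\infty\frac{v\rho_0}{v+\theta}\der\theta$. The difference $\Delta=\kf-v^{2/3}-2v^{1/3}-1$ is $O(|v|^{-1/3})$ at infinity and $O(|v|^{-1/2})$ at zero. Cauchy's formula gives
\[
\Delta(v)=-\frac1\pi\int_0^\infty\frac{\operatorname{Im}\Delta(-\theta+i0)}{v+\theta}\der\theta=k_-(v)+\int_0^\infty\frac{\theta(\rho_0-\rho_+)}{v+\theta}\der\theta,
\]
where $\rho_+=0$ on $(0,1)$. This is the decomposition, with $\kappa=1+\int_0^\infty(\rho_0-\rho_+)$. In terms of $\mathrm B_1=\mathrm B(\frac13,\frac32)=2.5239\ldots$ and $\mathrm B_2=\mathrm B(\frac23,\frac32)=1.1087\ldots$,
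\[
\kappa=1+\frac{\sqrt3}{2\pi}\Big(\frac54\mathrm B_1+7\mathrm B_2\Big)=4.009\ldots,\qquad
\int_1^\infty\frac{\rho_+}{\theta^2}\der\theta=\frac{\sqrt3}{2\pi}\Big(\frac2{11}\mathrm B_1+\frac8{13}\mathrm B_2\Big)=0.314\ldots
\]

Next, $\int\rho_-=\frac12+\frac1\pi\mathrm B(\frac56,\frac32)-\frac1{2\pi}\mathrm B(\frac76,\frac32)=0.680\ldots$. For $z=\theta^{1/3}\in(0,1)$, the tangents at $z=\frac12$ and the inequality of means give
\[
\pi^2\theta\rho_-^2=\big(1+z-\tfrac12z^2\big)^2(1-z^3)\le\tfrac34\big(\tfrac98+\tfrac z2\big)^2\big(\tfrac53-z\big)\le\tfrac34\big(\tfrac{47}{36}\big)^3<1.3^2 .
\]
The last integral in \eqref{rhominus} is $\operatorname{Re}k_-(i/2)$. Since $\operatorname{Re}\kf(i/2)=4.474\ldots$ and $\operatorname{Re}k_+(i/2)\le\frac14\int\rho_+\theta^{-2}<0.08$, it exceeds $4.47-4.01-0.08=0.38$.
\end{proof}

For a function $\phi$ of $q$ we write
\[
[\phi]=\int_0^\infty e^{-q}\phi^2\der q,\qquad\{\phi\}=\int_0^\infty(1-e^{-q})\phi^2\der q .
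\]
In particular $X=[n]+\{n\}$ and $Y=[m]+\{m\}$. For fixed $\theta>0$ we put
\[
p(q)=\Big\langle g,\frac{ve^{-qv}}{v+\theta}\Big\rangle,\qquad\zeta=-p'.
\]
Then $p\in H^2(0,\infty)$ and, since $m(0)=0$,
\begin{equation}\label{rel}
m=\theta p+\zeta,\qquad n=\theta\zeta-\zeta',\qquad p(0)=\int_0^\infty e^{-\theta q}m\,\der q,\qquad\zeta(0)=-\theta p(0)=\int_0^\infty e^{-\theta q}n\,\der q .
\end{equation}
Expanding the squares and integrating by parts, we find
\begin{align}
[m]&=\theta(\theta-1)[p]+\theta p(0)^2+[\zeta],\label{m}\\
[n]&=\theta(\theta-1)[\zeta]+\theta\zeta(0)^2+[\zeta'],\label{n1}\\
\{n\}&=\theta^2\{\zeta\}+\theta[\zeta]+\{\zeta'\}.\label{n2}
\end{align}

\begin{lem}\label{identities}
For $k=1$,
\begin{equation}\label{const}
E_0=-\{m\}-\tfrac12[w],\qquad E_1=-\{n\}-2[m]+\tfrac12[w].
\end{equation}
For $k=v/(v+\theta)$ we have $u=p(0)-p$ and
\begin{equation}\label{incr}
\begin{aligned}
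E_0&=\tfrac{\theta-1}2[u]-\tfrac\theta2p(0)^2-\{\zeta\},\\
E_1&=\big(\tfrac32\theta-2\big)[\zeta]+\zeta(0)^2-\{\zeta'\}-\tfrac{\theta-1}2[u].
\end{aligned}
\end{equation}
For $k=1/(v+\theta)$ we have $u=\int_0^qp$ and
\begin{equation}\label{decr}
\begin{aligned}
E_0&=-\theta\{p\}-\tfrac32[p]+\tfrac{1-\theta}2[u],\\
E_1&=-\theta\{\zeta\}-\tfrac52[\zeta]-\big(\theta+\tfrac32\big)p(0)^2+\big(\tfrac52-2\theta\big)[p]-\tfrac{1-\theta}2[u].
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
Let $I_{ij}=\int_0^\infty u^{(i)}V^{(j)}\der q$. We have $V'=(1-e^{-q})u'+e^{-q}u$ and $V''=(1-e^{-q})u''+e^{-q}(2u'-u)$. As $u(0)=0$, integration by parts gives
\begin{gather*}
I_{11}=\{u'\}+\tfrac12[u],\qquad I_{12}=-I_{21}=\tfrac32[u']-\tfrac12[u],\qquad I_{22}=\{u''\}+2[u']-\tfrac12[u]-u'(0)^2,\\
I_{32}=-\tfrac52[u'']+\tfrac52[u']-\tfrac12[u]-\tfrac32u'(0)^2-2u'(0)u''(0),
\end{gather*}
the last formula being needed only in the third case. In the first case $u=w$, so $E_0=-I_{11}$ and $E_1=-I_{22}$. In the second case $u'=\zeta$ and $w'=\theta p+u'$. Thus $E_1=\theta I_{12}-I_{22}$ and $E_0=-\theta\int pV'-I_{11}$, where $\int pV'=\int(1-e^{-q})uu'=\frac12p(0)^2-\frac12[u]$. In the third case $w'=\theta u'-u''$ and $u''(0)=\theta p(0)$. Thus $E_0=-\theta I_{11}+I_{21}$ and $E_1=-\theta I_{22}+I_{32}$.
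\end{proof}

We denote by $\phi_0,\phi_1,\ldots$ the coefficients of a function $\phi$ in the Laguerre polynomials $1,\,1-q,\ldots$, which form an orthonormal basis of $L^2(e^{-q}\der q)$. We use two standard facts. The function $\int_0^q\phi$ has coefficients $\phi_0,\ \phi_1-\phi_0,\ \phi_2-\phi_1,\ldots$, and
\begin{equation}\label{lag}
\sum_jj\phi_j^2=\int_0^\infty qe^{-q}\phi'^2\der q\le\{\phi'\}.
\end{equation}
In particular,
\begin{equation}\label{w}
[w]=m_0^2+W=2[m]-2\sum_{j\ge0}m_jm_{j+1},\qquad W:=\sum_{j\ge0}(m_j-m_{j+1})^2 .
\end{equation}
With $b_0=p(0)$ and $b_{j+1}=\zeta_j$, we also have
\begin{equation}\label{b}
p_j=b_j-b_{j+1},\qquad m_j=\theta b_j+(1-\theta)b_{j+1}.
\end{equation}
Hence $m_j-m_{j+1}=\theta p_j+(1-\theta)p_{j+1}$, which gives
\begin{equation}\label{W}
W=\theta p_0^2+P+\theta(\theta-1)D,\qquad P:=\sum_{j\ge1}p_j^2,\qquad D:=\sum_{j\ge0}(p_j-p_{j+1})^2 .
\end{equation}

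\subsection{Estimates for the increasing and the decreasing part}

\begin{lem}\label{plus}
We have
\begin{align}
Q_L[k_+]&\le0.81X+1.9\{n\}+2.1[m]&&\text{for }L\le1,\label{plus1}\\
E_0[k_+]&\le1.38W+2m_0^2+0.375[m]+\frac{\sqrt3}4\,\frac{L^{1/6}-1}{L^2-1}(X+L^2Y)&&\text{for }L>1.\label{plus2}
\end{align}
\end{lem}

\begin{lem}\label{minus}
We have $E_0[k_-]\le0.35W$ and $Q_1[k_-]\le1.4[m]$. For $L\le1$, with $\epsilon=1-L^2$ and $\gamma=0.38\min\{L^2,\frac14\}$,
\begin{equation}\label{minus1}
Q_L[k_-]\le0.294\big(\tfrac54+\tfrac34L^2\big)L^{-3/2}X+(0.35\epsilon+1.75L^2)\{n\}-\gamma\{m\}.
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{plus}]
Let $\bar\rho=(1-\frac1{2\theta})\rho_0\ge\rho_+$. With $\theta=z^3$ we have $\bar\rho\,\der\theta=\frac{3\sqrt3}{2\pi}(z+2)(1-\frac1{2z^3})\der z$, so the following integrals are elementary:
\begin{gather}
\int_1^{27/8}\theta\bar\rho=2.0984\ldots,\qquad\int_{27/8}^{27}\bar\rho=4.9964\ldots,\qquad\int_{27/8}^{27}\frac{\bar\rho}\theta=0.5110\ldots,\qquad\int_{27}^\infty\frac{\bar\rho}\theta=0.3655\ldots,\label{int1}\\
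\frac12\int_1^{T}(\theta-1)\bar\rho=1.377\ldots,\qquad\frac12\int_T^\infty\frac{\bar\rho}\theta=0.374\ldots,\qquad T:=1.7^3 .\label{int2}
\end{gather}
Below, $E_0$ and $Q_L$ refer to $k=v/(v+\theta)$ with $\theta>1$.

\textbf{Step 1. Proof of \eqref{plus1}.} For $L\le1$, \eqref{incr} gives
\[
Q_L\le H:=\big(\tfrac32\theta-2\big)[\zeta]+\zeta(0)^2-\{\zeta'\}.
\]
For $\theta\le\frac{27}8$ we use $H\le\theta[\zeta]+\zeta(0)^2\le\theta[m]$, which follows from \eqref{m}. For $\theta>27$ we use $H\le\frac3{2\theta}[n]=\frac3{2\theta}(X-\{n\})$, which follows from \eqref{n1}. In between, we note that $0\le\{\zeta'+c\zeta\}=\{\zeta'\}+c^2\{\zeta\}-c[\zeta]$. With $c=\frac35\theta$ and \eqref{n2}, this gives $\frac32\theta[\zeta]\le\{\zeta'\}+\frac9{16}\{n\}$. We multiply by $1-\frac4{3\theta}$ and use $\zeta(0)^2\le X/(2\theta)$, from \eqref{rel}, to get
\[
H\le\frac X{2\theta}+\Big(\frac9{16}-\frac3{4\theta}\Big)\{n\}.
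\]
The three upper bounds are non-negative, so we may integrate them against $\bar\rho$. By \eqref{int1}, the result is at most $2.1[m]+0.805X+1.88\{n\}$.

\textbf{Step 2. Two bounds for $E_0$.} We have $[u]=(p(0)-p_0)^2+P$ and, by \eqref{b}, $m_0=p(0)+(\theta-1)p_0$. So \eqref{incr} can be written in two ways:
\[
E_0+\{\zeta\}=\tfrac{\theta-1}2(\theta p_0^2+P)-\tfrac12m_0^2=\tfrac{\theta-1}2[p]+\tfrac12p(0)^2-p(0)m_0 .
\]
By \eqref{W} and \eqref{m}, it follows that $E_0\le\frac{\theta-1}2W$ and $E_0\le\frac1{2\theta}[m]-p(0)m_0$. We use the first bound for $\theta\le T$ and the second for $\theta>T$. By \eqref{int2},
\begin{equation}\label{step2}
E_0[k_+]\le1.38W+0.375[m]-\int_T^\infty p(0)m_0\,\rho_+\der\theta .
\end{equation}

\textbf{Step 3. The last term.} The function $m'+Lm$ has squared $L^2$ norm $X+L^2Y$. Its scalar products with the unit vectors $\sqrt{2\theta}e^{-\theta q}$ and $\sqrt2e^{-q}$ are
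\[
\xi=\sqrt{2\theta}\,(\theta+L)p(0),\qquad\xi_1=\sqrt2\,(1+L)m_0 .
\]
Thus $(\xi-\xi_1)^2\le\frac{2(\sqrt\theta-1)^2}{1+\theta}(X+L^2Y)$. For $c\ge0$ we have $-\xi\xi_1-c\xi_1^2\le\frac{(\xi-\xi_1)^2}{4(1+c)}$. Since $\theta\ge1$, this gives
\[
-p(0)m_0-\frac c{\sqrt\theta}m_0^2\le\frac{-\xi\xi_1-c\xi_1^2}{2\sqrt\theta(\theta+L)(1+L)}\le\frac{(\sqrt\theta-1)^2(X+L^2Y)}{4(1+c)\sqrt\theta(1+\theta)(\theta+L)(1+L)} .
\]
Put $x=\theta^{-1/6}$, which is less than $0.77$ for $\theta>T$, and choose $c=2x^2(1-x)$. We have $\rho_+\le\frac{\sqrt3}{2\pi}x^2(1+2x^2)$, and therefore
\[
\int_T^\infty\frac c{\sqrt\theta}\rho_+\der\theta\le\frac{6\sqrt3}\pi\int_0^{0.77}(1+2x^2)(1-x)\der x=1.991\ldots<2 .
\]
Also $(\sqrt\theta-1)^2=\theta(1-x^3)^2$ and $(1+2x^2)(1-x^3)^2\le1+c$. Hence the last term in \eqref{step2} is at most
\[
2m_0^2+\frac{\sqrt3}{8\pi}\,\frac{X+L^2Y}{1+L}\int_0^\infty\frac{\theta^{1/6}\der\theta}{(1+\theta)(\theta+L)} .
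\]
The integral equals $2\pi(L^{1/6}-1)/(L-1)$, and \eqref{plus2} follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{minus}]
Now $E_0$, $E_1$ and $Q_L$ refer to $k=1/(v+\theta)$ with $0<\theta<1$. In this case $[u]=p_0^2+D$.

\textbf{Step 1. The first two bounds.} By \eqref{decr}, \eqref{W} and $D\le2p_0^2+4P$,
\[
\tfrac12W-E_0\ge(1+\theta)p_0^2+2P-\tfrac{1-\theta^2}2D\ge0 .
\]
By \eqref{decr} and \eqref{m},
\[
2[m]-Q_1\ge\tfrac92[\zeta]+\big(3\theta+\tfrac32\big)p(0)^2-(1-2\theta^2)[p]\ge\tfrac92[\zeta]+\tfrac32p(0)^2-[p]=\tfrac92\big[\zeta+\tfrac13p\big]\ge0 .
\]
It remains to integrate and use $\int\rho_-\le0.7$.

\textbf{Step 2. An expansion of $Q_L$.} Let $\Sigma_i=\sum_{j\ge1}b_jb_{j+i}$. From \eqref{b},
\begin{gather*}
[\zeta]=\Sigma_0,\qquad[p]=b_0^2-2b_0b_1+2\Sigma_0-2\Sigma_1,\\
[u]=2b_0^2-6b_0b_1+2b_0b_2+6\Sigma_0-8\Sigma_1+2\Sigma_2 .
\end{gather*}
We insert these in \eqref{decr} and write $Q_L=\epsilon E_1+L^2Q_1$. The result is
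\begin{equation}\label{expansion}
Q_L=-\theta\big(\{\zeta\}+L^2\{p\}\big)-\Big(b_0(2m_0+\epsilon m_1)+\frac{L^2}2b_0^2\Big)+\epsilon\,\Gamma_0+L^2\Gamma_1,
\end{equation}
where
\[
\Gamma_0=-\big(\tfrac12+\theta\big)\Sigma_0-\Sigma_1-(1-\theta)\Sigma_2,\qquad
\Gamma_1=-\theta b_0^2+2\theta b_0b_1-\big(\tfrac12+4\theta\big)\Sigma_0+(4\theta-2)\Sigma_1 .
\]

\textbf{Step 3. The terms $\Gamma_0$ and $\Gamma_1$.} Let $N=\sum_jjb_{j+1}^2$. By \eqref{lag} and \eqref{n2}, $N\le\{\zeta'\}\le\{n\}$. We claim that $\Gamma_0\le\frac12N$ and $\Gamma_1\le\frac52N$ for every square-summable sequence $b$. Both forms are affine in $\theta$, so it suffices to consider $\theta=1$ and $\theta=0$. At $\theta=1$ both are non-positive, because $|\Sigma_1|\le\Sigma_0$. At $\theta=0$,
\begin{align*}
\Gamma_0&=-\tfrac12(b_1+b_2+b_3)^2-\tfrac12\sum_{j\ge4}b_j^2-\sum_{j\ge3}b_jb_{j+1}-\sum_{j\ge2}b_jb_{j+2}\le\tfrac12b_2^2+b_3^2+\tfrac32\sum_{j\ge4}b_j^2,\\
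\Gamma_1&=-\tfrac12(b_1+2b_2)^2+\tfrac32b_2^2-\tfrac12\sum_{j\ge3}b_j^2-2\sum_{j\ge2}b_jb_{j+1}\le\tfrac52b_2^2+\tfrac32\sum_{j\ge3}b_j^2 .
\end{align*}
This proves the claim and, after integration, gives the term with $\{n\}$ in \eqref{minus1}.

\textbf{Step 4. The terms with $b_0$.} We have $m_0=-\int e^{-q}n$ and $m_1=\int qe^{-q}n$. Together with \eqref{rel}, this shows that
\[
J:=2m_0+\epsilon m_1-3\theta^2b_0=-\int_0^\infty\big((2-\epsilon q)e^{-q}-3\theta e^{-\theta q}\big)n\,\der q .
\]
The function multiplying $n$ has squared $L^2$ norm
\[
2-\epsilon+\frac{\epsilon^2}4-6\theta\Big(\frac2{1+\theta}-\frac\epsilon{(1+\theta)^2}-\frac34\Big)\le2-\epsilon+\frac{\epsilon^2}4\le\frac54+\frac34L^2 .
\]
Hence the second term in \eqref{expansion} equals
\[
-b_0J-\Big(\frac{L^2}2+3\theta^2\Big)b_0^2\le\frac{J^2}{2L^2+12\theta^2}\le\frac{(\frac54+\frac34L^2)X}{2L^2+12\theta^2}.
\]
By the pointwise bound in \eqref{rhominus},
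\[
\int_0^1\frac{\rho_-\der\theta}{2L^2+12\theta^2}\le\frac{1.3}{2\sqrt2\cdot6^{1/4}}L^{-3/2}\le0.294L^{-3/2}.
\]

\textbf{Step 5. The first term.} From $m=\theta p+\zeta$ we get $L^2m^2\le(\theta^2+L^2)(\zeta^2+L^2p^2)$. Therefore
\[
\theta\big(\{\zeta\}+L^2\{p\}\big)\ge\frac{\theta L^2}{\theta^2+L^2}\{m\}\ge\min\big\{L^2,\tfrac14\big\}\frac\theta{\theta^2+1/4}\{m\},
\]
and the last bound in \eqref{rhominus} gives the term $-\gamma\{m\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{form}]
By \eqref{w}, $[w]\le4[m]$. So both expressions in \eqref{const} are non-positive, and we may replace $\kappa$ by $4$ in Lemma \ref{decomp}.

\textbf{Step 1. The case $L\le1$.} By \eqref{const} and \eqref{w},
\[
4Q_L[1]=-4\{n\}-4L^2Y-4[m]-4\epsilon\sum m_jm_{j+1}.
\]
We add \eqref{plus1} and \eqref{minus1}, and use $\{m\}=Y-[m]$, $\gamma\le0.1$ and \eqref{lag}. This gives
\[
Q_L[\kf]\le A(L)X-B(L)L^2Y-\epsilon\sum_{j\ge0}\big((1.8+1.75j)m_j^2+4m_jm_{j+1}\big).
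\]
The sum is non-negative, since $4|m_0m_1|\le1.8m_0^2+2.3m_1^2$ and $4|m_jm_{j+1}|\le m_j^2+4m_{j+1}^2$ for $j\ge1$.

\textbf{Step 2. The case $L>1$.} We write $Q_L=Q_1+(L^2-1)E_0$. By \eqref{const}, \eqref{w} and Lemmas \ref{plus} and \ref{minus},
\begin{align*}
Q_1[\kf]&\le0.81X-2\{n\}-4\{m\}-4.5[m],\\
(L^2-1)E_0[\kf]&\le(L^2-1)\big(0.375[m]-4\{m\}\big)+0.4331(L^{1/6}-1)(X+L^2Y).
\end{align*}
In the second line, the term $-2[w]=-2m_0^2-2W$ from the constant part has absorbed $2m_0^2+1.73W$.

We now need the inequality
\begin{equation}\label{hardy}
\{n\}+\frac{[n]}{2c+2}+c^2\{m\}\ge\Big(1+\frac52c\Big)[m]\qquad(c>0).
\end{equation}
To prove it, let $\Omega=1-e^{-q}+\frac{e^{-q}}{2c+2}$ and $\phi=(1-e^{-q})e^{-cq}$. A direct computation gives $-(\Omega\phi')'=U\phi$ with $U=(1+\frac52c)e^{-q}-c^2(1-e^{-q})$. For $m\in C_c^\infty(0,\infty)$, it follows that $\int(\Omega m'^2-Um^2)=\int\Omega\phi^2((m/\phi)')^2\ge0$. By density, \eqref{hardy} holds on $H^1_0$.

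Take $c=1.7L-1.25$, so that $\frac3{4(c+1)}\le0.518/L$, and apply \eqref{hardy} to $\frac32\{n\}$. We obtain
\begin{align*}
Q_L[\kf]\le{}&\Big(0.81+\frac{0.518}L\Big)X+0.4331(L^{1/6}-1)(X+L^2Y)\\
&-(6.375L-0.335L^2-2.34375)\{m\}-(6.375L-0.375L^2+1.6875)[m].
\end{align*}
Both brackets in the last line are at least $6.375L-0.375L^2-2.35$. This gives the stated $A$ and $B$.
\end{proof}

\section{The case of spherical particles}\label{sec:1d}

\subsection{Moment estimates}

The first estimate has non-explicit constants and applies to both models. The second one provides the constants in \eqref{good}.

\begin{prop}\label{rough}
Let $F$ be as in Theorem \ref{main}, or the volume marginal of a solution $f$ as in Theorem \ref{main2}. Then $M_1(F(t))=1$ for all $t$, and there are $C,t_*>0$ such that
\begin{gather}
M_0(\tilde F(t))+\frac1t\int_t^{2t}M_{-1/2}(\tilde F(\tau))\der\tau\le C\qquad\text{for }t\ge t_*,\label{r1}\\
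\limsup_{t\to\infty}\,\langle\tilde F(t),v\min\{v,R\}\rangle\le C\qquad\text{for every }R>0 .\label{r2}
\end{gather}
If $M_2(F(0))<\infty$, then also $M_2(\tilde F(t))\le C$ for $t\ge t_*$.
\end{prop}

\begin{prop}\label{sharp}
For every $C_0$ there is $C_1$ with the following property. Let $t_0>0$, and let $F$ solve \eqref{1d} on $[t_0,\infty)$ with $M_1=1$ and $M_0(\tilde F)+M_2(\tilde F)\le C_0$. Then $F$ satisfies \eqref{good} for $t\ge C_1t_0$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{rough}]
We test only with functions of $v$, for which the fusion term vanishes, and we use only that the kernel is comparable to $\Kf$. Lipschitz functions vanishing at zero are admissible, so $M_1$ is constant.

We test with $\sqrt{v+\varepsilon}-\sqrt\varepsilon$ and let $\varepsilon\to0$, using monotone convergence. Since
\[
\Kf\,\big(\sqrt v+\sqrt{v'}-\sqrt{v+v'}\big)=\frac{2(v^{1/3}+v'^{1/3})^2\sqrt{v+v'}}{\sqrt v+\sqrt{v'}+\sqrt{v+v'}}\ge(vv')^{1/3},
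\]
H\"older's inequality gives $-\dot M_{1/2}\gtrsim M_{1/3}^2\ge M_{1/2}^{8/3}$. Thus $M_{1/2}\lesssim t^{-3/5}\lesssim s^{-1/2}$.

Next let $\varphi=v\min\{v,R\}$ and $Z_R=\langle F,\varphi\rangle$. For $v'\le v$ we have $0\le\chi_\varphi\le2v'\min\{v,R\}$, hence $\Kf\chi_\varphi\lesssim v'^{1/2}v\min\{v,R\}^{2/3}$. By Jensen's inequality, $\dot Z_R\lesssim t^{-3/5}Z_R^{2/3}$. Therefore
\[
Z_R(t)\le4Z_R(0)+Cs(t)
\]
with $C$ independent of $R$. Letting $R\to\infty$ gives the claim on $M_2$. In general $Z_R(0)=o(R)$ as $R\to\infty$, and replacing $R$ by $Rs(t)$ gives \eqref{r2}.

By these two estimates, there is $R$ such that at least half of the mass lies in $[1,Rs(t)]$ for all large $t$. For $q\ge1$ let $\nu=(1-e^{-qv})F(t)$ and $\Psi=M_0(\nu)$. Then $M_{2/3}(\nu)\gtrsim s^{-1/3}$ for large $t$, uniformly in $q$. By \eqref{Kbounds} and the Cauchy--Schwarz inequality,
\[
-\dot\Psi\gtrsim s^{-1/3}M_{-1/2}(\nu)\ge s^{-1/3}\frac{\Psi^2}{M_{1/2}(F)}\gtrsim\dot s\,\Psi^2 .
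\]
Hence $\Psi\lesssim1/s$ for large $t$. Integrating the first inequality over $[t,2t]$ and letting $q\to\infty$, we obtain \eqref{r1}.
\end{proof}

The same approximations show that we may test with $1$ when $M_0$ is finite, and with $v^2$ when $M_2$ is locally bounded. In particular $M_0$ is non-increasing.

\begin{proof}[Proof of Proposition \ref{sharp}]
Let $R=M_0M_2$ and $\bar R=\max\{R,3\}$. We will prove that
\begin{equation}\label{odes}
\dot M_2\le6.92\,(\bar R/3)^{1/2}M_2^{1/6},\qquad-\dot M_0\ge4\bar R^{-1/3}M_0^{11/6}.
\end{equation}

\textbf{Step 1. Conclusion from \eqref{odes}.} Since $4\sqrt3>6.928$, at almost every time when $R\ge3$ we have $\dot R/R\le-0.008M_2^{-5/6}\le-c/t$, with $c=c(C_0)>0$. As $R\le C_0^2$, it follows that $R\le3$ for $t\ge C't_0$, with $C'=C'(C_0)$. From then on,
\[
\frac{\der}{\der t}M_2^{5/6}\le2.076\,\frac{\der}{\der t}s^{5/6},\qquad\frac{\der}{\der t}M_0^{-5/6}\ge\frac1{1.202}\,\frac{\der}{\der t}s^{5/6}.
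\]
Since $2.076^{6/5}<2.41$ and $1.202^{6/5}<1.25$, the proposition follows.

\textbf{Step 2. The bound for $\dot M_2$.} Let $\mathbb E$ be the mean with respect to the probability measure $vv'F(\der v)F(\der v')$, so that $\dot M_2=\mathbb E\Kf$. Put
\[
\Theta=\frac{(v+v')^2}{vv'},\qquad\xi=\frac{(v^{1/3}+v'^{1/3})^3}{\sqrt{vv'}}\ge8 .
\]
Then $\Kf=(v+v')^{1/6}\Theta^{1/6}\xi^{2/3}$ and $\sqrt\Theta=\xi-3\xi^{1/3}$. With $\lambda=(\bar R/3)^{1/2}\ge1$ we have $\mathbb E\Theta=2+2R\le8\lambda^2$. The function $\xi-3\xi^{1/3}$ is convex and increasing on $[8,\infty)$, and it exceeds $\sqrt8\,\lambda$ at $\xi=9.09\lambda$. By Jensen's inequality, $\mathbb E\xi\le9.09\lambda$. H\"older's inequality now gives
\[
\mathbb E\Kf\le(2M_2)^{1/6}(8\lambda^2)^{1/6}(9.09\lambda)^{2/3}\le6.92\,\lambda M_2^{1/6}.
\]

\textbf{Step 3. Two pointwise inequalities.} The first is
\begin{equation}\label{Klow}
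\Kf(v,v')\ge2\sqrt2\,\big(v^{1/2}v'^{-1/3}+v^{-1/3}v'^{1/2}\big).
\end{equation}
By homogeneity we may take $vv'=1$. With $z=v^{1/3}+v^{-1/3}=2+h$, the difference of the squares of the two sides is
\[
z^7-11z^5+40z^3-40z-16=8h+32h^2+160h^3+170h^4+73h^5+14h^6+h^7\ge0 .
\]
The second is
\begin{equation}\label{hermite}
\omega(x):=x^{-1/3}+2\sqrt x-\tfrac23x+\tfrac1{40}x^2\ge2.34\qquad(x>0).
\end{equation}
By Descartes' rule of signs, $\omega'$ has at most three zeros. Its values at $0.6$, $0.7$, $5$, $5.5$ are $-0.0043\ldots$, $0.027\ldots$, $-0.008\ldots$, $0.0004\ldots$. So the local minima of $\omega$ lie in $[0.6,0.7]$ and $[5,5.5]$, and $\omega$ is convex on both intervals. The tangents at $0.6$ and $5.5$, where $\omega$ equals $2.3438\ldots$ and $2.3465\ldots$, give \eqref{hermite}.

\textbf{Step 4. The bound for $\dot M_0$.} Under the probability measure $F/M_0$, the variable $x=M_0v$ has mean $1$ and second moment $R$. Let $S$ and $S'$ be the means of $x^{1/2}$ and $x^{-1/3}$. By \eqref{Klow}, $-\dot M_0\ge2\sqrt2\,M_0^{11/6}SS'$. It remains to show that $SS'\ge\sqrt2\,\bar R^{-1/3}$.

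H\"older's and Jensen's inequalities give $S\ge\bar R^{-1/2}$ and $S'\ge S^{-2/3}$. The second one suffices if $\bar RS\ge\sqrt8$. Otherwise $(\log\bar R,\log S)$ lies in the triangle whose vertices correspond to $(\bar R,S)=(3,3^{-1/2})$, $(3,\sqrt8/3)$ and $(8,8^{-1/2})$. The function
\[
\sqrt2\,\bar R^{-1/3}S^{-1}+2S+\tfrac1{40}\bar R
\]
is convex in $(\log\bar R,\log S)$, and its values at the vertices are below $2.93$, $3.001$ and $2.91$. On the other hand, \eqref{hermite} gives $S'+2S+\frac1{40}\bar R\ge3.006$. Hence $S'\ge\sqrt2\,\bar R^{-1/3}S^{-1}$.
\end{proof}

\subsection{Convergence to the self-similar solution}

For $\lambda>0$ we define
\begin{equation}\label{Flambda}
F^\lambda(t)=\mathcal S_{\lambda^{6/5}}F(\lambda t)=\mathcal S_{1/s(t)}\tilde F(\lambda t).
\end{equation}
Since $\Kf$ has homogeneity $\frac16$, this transformation maps solutions of \eqref{1d} to solutions. Let $\mathcal Z$ be the set of solutions on $(0,\infty)$ with $M_1=1$ and $\sup_{t>0}(M_0+M_2)(\tilde F(t))<\infty$.

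\begin{prop}\label{rigid}
The set $\mathcal Z$ has at most one element, and any element satisfies \eqref{good} for all $t>0$.
\end{prop}

\begin{proof}
Proposition \ref{sharp} with $t_0\to0$ gives \eqref{good}. For two elements of $\mathcal Z$, the distance $d(\tilde F_1(t_0),\tilde F_2(t_0))$ is then bounded uniformly in $t_0$. We let $t_0\to0$ in Proposition \ref{contraction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1. Compactness.} Let $F$ be a solution on $[0,\infty)$ with unit mass. For $\varphi\in C^1_c(\mathbb R_{>0})$,
\begin{equation}\label{tails}
\Kf|\chi_\varphi|\lesssim v^{2/3}\min\{1,v'\}^{1/2}\qquad\text{for }v'\le v .
\end{equation}
By \eqref{r1}, $(M_0+M_1)(F^\lambda(t))$ is bounded as $\lambda\to\infty$, locally uniformly in $t>0$. So the functions $\langle F^\lambda(t),\varphi\rangle$ are locally equi-Lipschitz. By the Arzel\`a--Ascoli theorem, every sequence $\lambda\to\infty$ has a subsequence along which $F^\lambda(t)\to F^\infty(t)$ for all $t>0$.

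By \eqref{r1} and \eqref{r2}, no mass is lost at zero or at infinity, and $M_0(\tilde F^\infty)$ and $M_2(\tilde F^\infty)$ are bounded. By \eqref{tails}, the contribution to \eqref{weak} of the complement of $[1/R,R]^2$ is uniformly small for large $R$. We can thus pass to the limit in \eqref{weak}, and $F^\infty\in\mathcal Z$.

\textbf{Step 2. Identification of the limit.} Since solutions exist, Step 1 and Proposition \ref{rigid} show that $\mathcal Z$ has exactly one element. As $\mathcal Z$ is invariant under \eqref{Flambda}, this element has the form $F_G(t)=\mathcal S_{1/s(t)}G$, and $G$ obeys the stated bounds. It follows that $F^\lambda(t)\to F_G(t)$ as $\lambda\to\infty$, which is \eqref{conv} for compactly supported $\varphi$.

\textbf{Step 3. The number of particles.} The bound on $M_{-1/2}$ in \eqref{r1} and the conservation of mass give
\[
\int_{t_1}^{t_2}M_0(F^\lambda(t))\der t\to\int_{t_1}^{t_2}M_0(F_G(t))\der t\qquad\text{for }0<t_1<t_2 .
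\]
The integrands on the left are monotone and the one on the right is continuous. Therefore
\begin{equation}\label{number}
M_0(F^\lambda(t))\to M_0(G)/s(t)\qquad\text{for all }t>0 .
\end{equation}
So the total mass of $(1+v)\tilde F(t)$ converges to that of $(1+v)G$, and \eqref{conv} follows for all continuous $\varphi$ with $|\varphi|\lesssim1+v$.

\textbf{Step 4. The rate.} If $M_2(F(0))<\infty$, Propositions \ref{rough} and \ref{sharp} show that $F$ satisfies \eqref{good} for large $t$. Proposition \ref{contraction}, applied to $F$ and $F_G$, gives \eqref{rate}.
\end{proof}

\section{The case of a finite fusion rate}\label{sec:2d}

Let $f^\lambda(t)=\mathcal S_{\lambda^{6/5}}f(\lambda t)$, and let $F^\lambda$ be its volume marginal. By \eqref{Khyp}, $f^\lambda$ solves \eqref{2d} with the same $K$ and with fusion rate $r_\lambda(a,v)=\lambda\,r(\lambda^{4/5}a,\lambda^{6/5}v)$. By \eqref{rhyp},
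\begin{equation}\label{rlambda}
R_0\lambda^\delta a^\mu v^\sigma\le r_\lambda\le R_1\lambda^\delta a^\mu v^\sigma,\qquad\delta=\tfrac65\big(\tfrac23\mu+\sigma+\tfrac56\big).
\end{equation}
For $\delta>0$, the long-time limit is thus a fast fusion limit in the sense of \cite{CV}. The uniform moment bounds on the initial data required there are not available for $f^\lambda$, so we argue directly. Testing with $1$ and using \eqref{r1}, we have for $0<t_1<t_2$ and large $\lambda$
\begin{equation}\label{collisions}
\frac12\int_{t_1}^{t_2}\iint K\,f^\lambda(\der\eta)f^\lambda(\der\eta')\der t=M_0(F^\lambda(t_1))-M_0(F^\lambda(t_2))\le\frac C{s(t_1)} .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main2}]
We write $\mathsf e=a-c_0v^{2/3}$ for the excess area. In the first three steps we assume that $\delta>0$.

\textbf{Step 1. Decay of the excess area.} Let $\psi(\mathsf e)=1-(1+\mathsf e)^{-\mu}$ for $\mathsf e\ge0$, extended to a bounded $C^1$ function on $\mathbb R$ with bounded derivative. Let $\xi\in C^1_c(\mathbb R_{>0})$ with $0\le\xi\le1$, and put $J_\lambda(t)=\langle f^\lambda(t),\xi(v)\psi(\mathsf e)\rangle$. For $v$ in the support of $\xi$ and $\mathsf e\ge0$ we have $a\gtrsim1+\mathsf e$, and hence
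\[
a^\mu v^\sigma\mathsf e\,\psi'(\mathsf e)\gtrsim\frac{\mathsf e}{1+\mathsf e}\gtrsim\psi(\mathsf e).
\]
By \eqref{weak2}, \eqref{rlambda} and \eqref{collisions}, there is $c>0$, independent of $\lambda$, such that
\begin{equation}\label{J}
\dot J_\lambda+c\lambda^\delta J_\lambda\le-\frac{\der}{\der t}M_0(F^\lambda).
\end{equation}
Since $J_\lambda\le M_0(F^\lambda)$, it follows that $\int_{t_1}^{t_2}J_\lambda\,\der t\to0$ as $\lambda\to\infty$.

\textbf{Step 2. The volume marginal.} By Proposition \ref{rough}, we can extract limits $F^\infty$ of $F^\lambda$ as in Step 1 of the proof of Theorem \ref{main}. For $v,v'$ in a compact subset of $\mathbb R_{>0}$ and any $\varepsilon>0$, the continuity and the bounds of $K$, together with \eqref{Khyp}, give
\[
|K(\eta,\eta')-\Kf(v,v')|\le\varepsilon+C_\varepsilon\big(\psi(\mathsf e)+\psi(\mathsf e')\big)\qquad(\mathsf e,\mathsf e'\ge0).
\]
By Step 1 above and \eqref{tails}, $F^\infty$ solves \eqref{1d}. Thus $F^\infty\in\mathcal Z$, that is, $F^\infty=F_G$. As before, \eqref{number} and \eqref{conv} hold for the marginal.

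\textbf{Step 3. Concentration on spheres.} For $0<t_1<1$, \eqref{J} gives
\[
J_\lambda(1)\le e^{-c\lambda^\delta(1-t_1)}M_0(F^\lambda(t_1))+M_0(F^\lambda(t_1))-M_0(F^\lambda(1)).
\]
We let $\lambda\to\infty$, use \eqref{number}, and then let $t_1\to1$. This shows that $J_\lambda(1)\to0$ for every $\xi$. Combined with the convergence of the marginal, it gives \eqref{conv2}.

\textbf{Step 4. The case $\delta\le0$.} Suppose that \eqref{conv2} holds. Then $f^\lambda(t)$ converges to the image $f_G(t)$ of $F_G(t)$ under $v\mapsto(c_0v^{2/3},v)$. Let $\eta_0$ be a point in the support of $f_G(1)$. The point $2\eta_0$ lies in $\{\mathsf e>0\}$, so there is $0\le\varphi\in C^1_c(\{\mathsf e>0\})$ with $\varphi(2\eta_0)>0$. By \eqref{conv2}, $f^\lambda(t)(\operatorname{supp}\varphi)\to0$ uniformly for $t\in[1,2]$.

We integrate \eqref{weak2} for $f^\lambda$ over $[1,2]$. The left side tends to zero. So does the fusion term, since $r_\lambda$ is bounded on $\operatorname{supp}\varphi$ uniformly in $\lambda\ge1$. The loss part of the coagulation term is at most
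\[
C\sup_{t\in[1,2]}f^\lambda(t)(\operatorname{supp}\varphi)\int_1^2(M_{-1/2}+M_{2/3})(F^\lambda(t))\der t,
\]
which tends to zero by \eqref{r1}. Hence the gain part tends to zero too. By Fatou's lemma, however, its lower limit is at least
\[
\frac12\int_1^2\iint K(\eta,\eta')\varphi(\eta+\eta')\,f_G(t,\der\eta)f_G(t,\der\eta')\der t>0 .
\]
This contradiction completes the proof.
\end{proof}

\end{document}
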